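\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfj}{\mathsf{j}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\mm}{\mathfrak{m}}
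\newcommand{\br}[1]{\langle#1\rangle}

\title[Euler limit with strong shocks]{The Euler limit of the non-cutoff Boltzmann equation with shocks of arbitrary strength, under hydrodynamic bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Derivations of Euler flows with shocks from the Boltzmann equation have relied on the existence and stability of kinetic shock profiles, and so have been confined to weak shocks. We prove the limit for shocks of arbitrary strength, conditionally on a priori bounds for the hydrodynamic fields. We consider planar solutions of the non-cutoff equation with hard potentials which obey the bounds of Imbert and Silvestre, and whose density changes by a factor of at most $8$ on the scale of the mean free path. This is twice the limiting compression of an Euler shock. If such solutions converge initially to a piecewise regular Euler flow, then they converge for as long as the flow stays piecewise regular, through interactions of shocks, rarefactions and contact discontinuities of any size. No shock profile is used. Instead, we show that a statistically steady shock layer, even a chaotic one, produces exactly the entropy prescribed by the Rankine--Hugoniot conditions.
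\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On scales much larger than the mean free path, a monatomic gas in planar motion is described by the compressible Euler equations
\begin{equation}\label{Euler}
\begin{split}
&\p_t\rho+\p_x(\rho u)=0,\\
&\p_t(\rho u)+\p_x(\rho u^2+\rho T)=0,\\
&\p_t\big(\tfrac12\rho u^2+\tfrac32\rho T\big)+\p_x\big(\tfrac12\rho u^3+\tfrac52\rho uT\big)=0
\end{split}
\end{equation}
for the density, velocity and temperature $V=(\rho,u,T)$. Solutions develop shocks, which are required to obey the Rankine--Hugoniot and Lax conditions. A basic problem of kinetic theory is to recover these discontinuous flows from the Boltzmann equation
\begin{equation}\label{Boltzmann}
\p_tF^\ep+\xi_1\p_xF^\ep=\frac1\ep Q(F^\ep,F^\ep),\qquad (t,x,\xi)\in[0,t_*]\times\TT\times\RR^3,
\end{equation}
as the Knudsen number $\ep$ tends to zero.

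The usual approach resolves each shock by a travelling wave of \eqref{Boltzmann}, and then proves that this wave is stable. For long-range interactions, travelling waves of small amplitude were constructed by Wynter \cite{Wyn}. For a strong shock there is no stability theory, and the layer might conceivably oscillate, or be chaotic and radiate sound. In this work we show that, under a priori bounds on the hydrodynamic fields, the limit does not depend on what happens inside the layer.

The collision operator is
\[
Q(G,F)(\xi)=\int_{\RR^3}\!\int_{\mathbb S^2}B(|\xi-\xi_*|,\cos\theta)\big[G(\xi_*')F(\xi')-G(\xi_*)F(\xi)\big]\dd\sigma\dd\xi_*,
\]
where $\xi',\xi_*'=\frac12(\xi+\xi_*)\pm\frac12|\xi-\xi_*|\sigma$, and $\theta$ is the angle between $\sigma$ and $\xi-\xi_*$.

\medskip
\noindent\textbf{The collision kernel.} We assume throughout that
\begin{equation}\label{kernel}
B=|\xi-\xi_*|^\gamma b(\cos\theta),\qquad c_b^{-1}\le\theta^{2+2s}b(\cos\theta)\le c_b\quad\text{on }(0,\pi],
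\end{equation}
with $\gamma>0$, $s\in(0,1)$ and $\gamma+2s\le2$. Since $Q(F,F)$ depends only on $b(\cos\theta)+b(-\cos\theta)$, this covers the kernels of \cite{Wyn}, and in particular the potentials $r^{1-p}$ with $p>5$.

\medskip
\noindent\textbf{The kinetic solutions.} By a solution of \eqref{Boltzmann} we mean a smooth solution $F^\ep\ge0$ which is even in $\xi_2$ and in $\xi_3$, and which decays rapidly in $\xi$ together with its derivatives. No uniformity in $\ep$ is required here. We make two a priori assumptions. The first is that of the conditional regularity theory \cite{IS}: for constants independent of $(\ep,t,x)$,
\begin{equation}\label{H1}
0<m_0\le\rho^\ep:=\int F^\ep\dd\xi\le M_0,\qquad\int|\xi|^2F^\ep\dd\xi\le E_0,\qquad\int F^\ep\log F^\ep\dd\xi\le H_0.
\end{equation}
The second limits the variation of the density on the scale of the mean free path: for all $\de,L>0$,
\begin{equation}\label{H2}
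\limsup_{\ep\to0}\ \sup\Big\{\frac{\rho^\ep(t,x)}{\rho^\ep(t',x')}\ :\ t,t'\ge\de,\ \ |t-t'|+|x-x'|\le L\ep\Big\}\le8.
\end{equation}
The density ratio across a shock of \eqref{Euler} is less than $4$ at every Mach number, so \eqref{H2} places no bound on the shock strength.

\medskip
\noindent\textbf{The fluid solutions.} We consider bounded weak solutions $\bar V\in C([0,t_*];L^1(\TT))$ of \eqref{Euler} with $\bar\rho$ and $\bar T$ bounded away from zero.

\begin{definition}\label{regular}
The solution $\bar V$ is \emph{piecewise regular} if each $(t_0,x_0)$ with $t_0<t_*$ has a forward neighbourhood $\{0<t-t_0<r,\ |x-x_0|<r\}$ in which, on each side of the particle path issuing from $(t_0,x_0)$, one of the following holds.
\begin{itemize}
\item[(R)] $\bar V$ is Lipschitz on $\{t\ge t_0+\de\}$ for every $\de>0$, and $\p_x\bar u$ is bounded below.
\item[(S)] $\bar V$ is Lipschitz on both sides of a single Lax shock, which issues from $(t_0,x_0)$ with nonzero strength.
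\end{itemize}
\end{definition}

Case (R) allows centred rarefactions, and the particle path may carry a contact discontinuity. The definition thus admits the wave pattern of every Riemann problem without vacuum, both initially and at later wave interactions. It excludes the instant at which a new shock forms from a gradient blow-up.

Finally, we write
\[
M_V=\frac{\rho}{(2\pi T)^{3/2}}e^{-|\xi-ue_1|^2/2T},\qquad H(F|M)=\int_{\RR^3}\Big(F\log\frac FM-F+M\Big)\dd\xi,
\]
and we let $D(F)=-\int Q(F,F)\log F\dd\xi$ be the entropy production and $\sfs=\log(T^{3/2}/\rho)$ the specific entropy. Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{kernel}. Let $\bar V$ be a piecewise regular solution of \eqref{Euler}, and let $F^\ep$ be solutions of \eqref{Boltzmann} satisfying \eqref{H1} and \eqref{H2}, with $\iint|\xi|^4F^\ep(0)\dd\xi\dd x$ bounded. If
\[
\lim_{\ep\to0}\int_\TT H\big(F^\ep(t,x)\,\big|\,M_{\bar V(t,x)}\big)\dd x=0
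\]
holds for $t=0$, then it holds for every $t\in[0,t_*]$. In particular $F^\ep(t)\to M_{\bar V(t)}$ in $L^1(\TT\times\RR^3)$, and collisions produce exactly the entropy of the Euler shocks:
\begin{equation}\label{anomaly}
\lim_{\ep\to0}\frac1\ep\int_0^t\!\!\int_\TT D(F^\ep)\dd x\dd t'=\int_\TT\bar\rho\,\bar\sfs(t)\dd x-\int_\TT\bar\rho\,\bar\sfs(0)\dd x.
\end{equation}
\end{theorem}

There is no smallness condition, and the data need not contain prepared layers. We stress that the theorem is conditional, as is the theorem of Desvillettes and Villani on convergence to equilibrium \cite{DV}. We do not prove that \eqref{H1} and \eqref{H2} hold for large data, and we obtain no rate of convergence. Assumption \eqref{H2} is not used when $\bar V$ has no shocks. Its constant comes from the algebraic Lemma \ref{algebra}, and we do not know whether the assumption can be removed.

We now discuss earlier work. The Euler limit for smooth flows goes back to Nishida \cite{Nis} and Caflisch \cite{Caf}. Weak shock profiles were constructed for cutoff kernels in \cite{CN,LY,MZ}, for the Landau equation in \cite{ABN}, and without cutoff in \cite{Wyn}. Building on such profiles, Yu \cite{Yu} approximated flows with weak non-interacting shocks by solutions for hard spheres. Huang, Wang, Wang and Yang \cite{HWWY} treated Riemann solutions with weak waves, and Choe, Kang and Kim \cite{CKK} recently did so by a kinetic form of the $a$-contraction method. All the results with shocks that we have found in the kinetic literature require the shocks to be weak.

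The $a$-contraction method, which compares a solution to a shifted shock in a weighted relative entropy, is due to Leger, Vasseur and Kang \cite{LV,KV16}. It was extended to piecewise smooth solutions by Krupa \cite{Kr}. It applies to large shocks, but only among Euler solutions having strong traces along curves. Limits of \eqref{Boltzmann} are not known to have such traces, or even to solve \eqref{Euler}. For inviscid limits of the barotropic Navier--Stokes equations, the trace condition was avoided by contraction estimates around the viscous profile, in \cite{KV21} for weak shocks and recently in \cite{Orb} for strong ones. Sections \ref{sec_relative} and \ref{sec_macro} follow the scheme of \cite{LV,KV16,Kr}, with rarefactions treated as in \cite{CFL} and contacts as in \cite{SV}. Our main contribution is Proposition \ref{RH}, which replaces both the traces and the profile.

\section{Preliminaries}

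Except in Section \ref{sec_relative}, we work in the kinetic variables $(t/\ep,x/\ep)$, so that $\ep=1$. We rely on the following result.

\begin{theorem}[{\cite[Theorem 1.2]{IS}, \cite{IMS}}]\label{IS}
Assume \eqref{kernel}, and let $F$ be an $x$-periodic solution with $\ep=1$ satisfying \eqref{H1}. Then $|\p^\alpha_{t,x,\xi}F|\le C_{\alpha,k}\br\xi^{-k}$ for $t\ge1$ and all $\alpha,k$. The constants depend on the kernel and on the bounds in \eqref{H1}, but not on the period or the final time. Moreover, $F$ is bounded below by a Gaussian at positive times.
\end{theorem}

The lower bound serves only to justify the $H$-theorem. We let $\ca K$ be the set of functions $F(\xi)\ge0$, even in $\xi_2$ and $\xi_3$, which satisfy \eqref{H1} and the above bounds on $\xi$-derivatives. It is compact in the Schwartz space, and its topology is that of $L^2$.

\subsection{Mass coordinates}

We use the coordinate $y$ defined by $\dd y=\rho\dd x-\rho u\dd t$. This change of variables is bi-Lipschitz, and preserves weak solutions \cite{Wag} and the form of the bounds in Theorem \ref{IS}. We write $\tau=1/\rho$, $p=T/\tau$, $U=(\tau,u,T)$ and $v=\xi-ue_1$, and define
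\begin{gather*}
\varpi=\int\big(v_1^2-\tfrac13|v|^2\big)F\dd\xi,\qquad q=\frac12\int v_1|v|^2F\dd\xi,\\
S=-\tau\int F\log F\dd\xi-\tfrac32(1+\log2\pi),\qquad J=-\int v_1F\log F\dd\xi,\\
\sfd=\iiint|\xi-\xi_*|^\gamma\Big(\sqrt{F'F_*'}-\sqrt{FF_*}\Big)^2\dd\sigma\dd\xi_*\dd\xi.
\end{gather*}
These are continuous functions on $\ca K$. We have $S\le\sfs$, so \eqref{H1} confines $U$ to a compact set of states. With
\[
\bU=\big(\tau,\ u,\ \tfrac12u^2+\tfrac32T\big),\qquad\bF=\big(-u,\ p+\varpi,\ (p+\varpi)u+q\big),
\]
the equation, its conservation laws and the $H$-theorem become
\begin{equation}\label{laws}
\p_tF+\rho v_1\p_yF=Q(F,F),\qquad\bU_t+\bF_y=0,\qquad\mm:=S_t+J_y\ge c_0\sfd.
\end{equation}
We write $\bU(U)$ and $\bF(U)$ for the values at the Maxwellian $M_U$, where $\varpi=q=0$.

For a reference state $\bar U$, we define
\begin{align*}
\ca E(F|\bar U)&=\tfrac12(u-\bar u)^2+\tfrac32(T-\bar T)+\bar p(\tau-\bar\tau)-\bar T(S-\bar\sfs),\\
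\ca Q(F|\bar U)&=(p+\varpi-\bar p)(u-\bar u)+q-\bar TJ.
\end{align*}
For constant $\bar U$ we have $\ca E_t+\ca Q_y=-\bar T\mm$, and a direct computation gives
\begin{equation}\label{EH}
\ca E(F|\bar U)=\tau\bar T\,H(F|M_{\bar U})\ge c|U-\bar U|^2+\bar T(\sfs-S).
\end{equation}

A shock with left state $U_-$ and right state $U_+$, located at $y=-\bar\jmath\,t$ with $\bar\jmath>0$, satisfies the Rankine--Hugoniot conditions when $\bF+\bar\jmath\,\bU$ takes the same value at $U_-$ and $U_+$. The Lax condition is $\bar\jmath>\sfc(U_-)$, where $\sfc=(5p/3\tau)^{1/2}$. We call such a triple $(U_-,U_+,\bar\jmath)$ a \emph{left shock}. Right-moving shocks are obtained by the reflection $(y,\xi_1)\mapsto(-y,-\xi_1)$.

\subsection{Strategy of the proof}

We observe the solution from a marker which follows the shock, and study the statistics of what it sees. This point of view is familiar for shocks in particle systems \cite{FKS}.

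Let $\Omega$ be the set of smooth maps $F:\RR^2_{t,y}\to\ca K$ which satisfy \eqref{laws}, the derivative bounds given by Theorem \ref{IS}, and
\begin{equation}\label{ratio}
\sup_{\RR^2}\tau\le8\inf_{\RR^2}\tau.
\end{equation}
It is a closed subset of the space $\Omega_0$ of all maps $\RR^2\to\ca K$ with a fixed large Lipschitz constant in $L^2$. The latter is compact and metrizable for locally uniform convergence. Given a Lipschitz function $\sfj:\ca K\to[j_*,N]$ with $j_*>0$, we define the \emph{marker} $h=h_F$ and a continuous flow on $\Omega_0$ by
\[
h'(t)=-\sfj\big(F(t,h(t))\big),\quad h(0)=0,\qquad\Phi_tF=F(t+\cdot\,,h(t)+\cdot\,).
\]
We write $\sfj_0=\sfj(F(0,0))$. For a left shock, a weight $a>0$ and a distance $z\ge0$, we set
\[
\Gamma_z(F)=a\,(\ca Q+\sfj_0\ca E)\big(F(0,z)|U_+\big)-(\ca Q+\sfj_0\ca E)\big(F(0,-z)|U_-\big).
\]
This is the rate at which the zone $|y-h|<z$ emits weighted relative entropy.

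\begin{proposition}\label{key}
Given a left shock of any strength, there exist a function $\sfj$ as above and constants $a\in(0,1)$, $c>0$ with the following property. For every left shock $(U_-,U_+,\bar\jmath)$ sufficiently close to the given one, and every $\Phi$-invariant probability measure on $\Omega$, the mean $\EE\Gamma_z$ is nonincreasing in $z$, and
\[
\lim_{z\to\infty}\EE\Gamma_z\le-c\,(\EE\sfj_0-\bar\jmath)^2.
\]
\end{proposition}

We deduce Theorem \ref{main} from this in Section \ref{sec_relative}. To prove the proposition, we must show that the waves emitted by the layer are dissipated, and do not escape to infinity at ever longer wavelengths. In Section \ref{sec_entropy} we show that entropy waves die out, using the gradient estimates of Section \ref{sec_CE}. This comes with no rate, and nonuniform entropy can prevent sound waves from breaking \cite{TY}. We therefore cannot use the large family of entropies of the isentropic system. Section \ref{sec_sound} eliminates the sound waves using only the three conservation laws and the smoothness of $F$. The proof of the proposition is completed in Section \ref{sec_macro}.

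\subsection{Estimates on the collision operator}

We write $L^1_k=L^1(\br\xi^k\dd\xi)$.

\begin{lemma}\label{micro}
For $F\in\ca K$ with hydrodynamic state $U$, we have $\|F-M_U\|_{L^1_k}\le C_k\sfd^{1/2}$ for all $k$, and
\[
|\varpi|+|q|+|J|+|S-\sfs|\le C\sfd^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $Q_0$ be the hard sphere operator, with kernel $|\xi-\xi_*|$. Factoring the difference of squares $F'F_*'-FF_*$ and using the Cauchy--Schwarz inequality and the moment bounds on $\ca K$, we get $\|Q_0(F,F)\|_{L^1_k}\le C_k\sfd^{1/2}$.

By \cite[Theorem 4.2]{GMM}, the linearization $L_0$ of $Q_0$ at the standard Maxwellian generates a semigroup on $L^1_k$, $k>2$, which decays exponentially on functions with zero mass, momentum and energy. Hence $\|G\|_{L^1_k}\le C\|L_0G\|_{L^1_k}$ for Schwartz functions of this kind. By scaling and translation, the same holds uniformly for the linearization at $M_U$. Taking $G=F-M_U$, we find
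\[
\|G\|_{L^1_k}\lesssim\sfd^{1/2}+\|G\|_{L^1_{k+1}}^2\lesssim\sfd^{1/2}+\|G\|_{L^1_k}^{3/2},
\]
where we have interpolated with the bounded $L^1_{k+4}$ norm. This proves the first claim when $\|G\|_{L^1_k}$ is small. Otherwise $\sfd$ is bounded below by compactness, since it vanishes only at Maxwellians.

The second claim follows from the first, because $|F\log F-M_U\log M_U|\le C\br\xi^2|G|$ for bounded $F\ge0$.
\end{proof}

\section{The Chapman--Enskog approximation}\label{sec_CE}

Formally, $\varpi$ and $q$ are proportional to $u_y$ and $T_y$, so the entropy production should control these gradients. We prove this in a weak form, which needs no separation of scales. Fix $F\in\Omega$, and let $\ca N$ be the space of distributions
\[
\p_tA_0+\p_yA_1+A_2\qquad\text{with}\quad|A_i|\le C\sfd^{1/2}.
\]
It is stable under multiplication by bounded Lipschitz functions. All constants in this section are uniform on $\Omega$.

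\begin{lemma}\label{CE}
The functions $u_y$, $T_y$, $T_t$, $p_t$ and $u_t+p_y$ belong to $\ca N$. In particular, if $\mm=0$ then $F$ is a constant Maxwellian.
\end{lemma}

\begin{proof}
Write $F=M+G$ with $M=M_U$, and let $\phi$ be a polynomial in $\xi$ with coefficients depending smoothly on $U$. By Lemma \ref{micro}, $\int\phi\,(\p_t+\rho v_1\p_y)G\dd\xi\in\ca N$. The weak form of $Q$ gives $|\int\phi\,Q(f,g)\dd\xi|\lesssim\|f\|_{L^1_k}\|g\|_{L^1_k}$ for large $k$. Since $Q(F,F)=Q(F,G)+Q(G,M)$, we conclude that
\[
\int\phi\,(\p_t+\rho v_1\p_y)M\dd\xi\in\ca N.
\]
For $\phi=v_1^2-v_2^2$ this integral is $2\rho^2Tu_y$, and for $\phi=v_1(|v|^2-5T)$ it is $5\rho^2TT_y$. Thus $u_y,T_y\in\ca N$. The other inclusions follow from the conservation laws
\[
\tau_t=u_y,\qquad u_t+p_y=-\varpi_y,\qquad\tfrac32T_t=-(p+\varpi)u_y-q_y.
\]
If $\mm=0$, then $F=M$ and $\ca N=\{0\}$. So $T$ is constant, $u=u(t)$, $p=p(y)$ and $u'(t)=-p'(y)$. Both sides of this identity are constant, and they vanish because $u$ is bounded.
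\end{proof}

Let $g^\sharp$ denote the convolution of $g$ with a fixed smooth probability density supported in the unit disc of $\RR^2$. Writing $\ca B$ for the disc of radius $2$ about $(t,y)$, we set
\[
\de(t,y)^2=\int_{\ca B}\sfd,\qquad\omega(t,y)^2=\de(t,y)^2+\inf_{c\in\RR}\int_{\ca B}|\sfs-c|^2.
\]

\begin{lemma}\label{Cacc}
At all points within distance $1$ of $(t,y)$ we have
\begin{equation}\label{pointwise}
|\nabla S^\sharp|+|J^\sharp|\le C\omega(t,y),\qquad|\sfs-S^\sharp|+|\varpi|+|q|\le C\omega(t,y)^{1/2}.
\end{equation}
For every square $R$ of side at least $10$, with concentric triple $3R$,
\begin{equation}\label{Cacc_eq}
\int_R\omega^2\le C\big(1+\mm(3R)\big).
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{pointwise} follows from Lemma \ref{micro}. For the second, we also use that $\sfs$, $\varpi$, $q$ are uniformly Lipschitz, and that a bounded Lipschitz function satisfies $\|g\|_{L^\infty(\ca B)}^2\lesssim\|g\|_{L^2(\ca B)}$.

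For each of the functions $n$ in Lemma \ref{CE}, we have $\|n\|_{H^{-1}(\ca B)}+|n^\sharp(t,y)|\lesssim\de$. We recall the inequality of Ne\v cas (see \cite{AG}),
\[
\inf_{c\in\RR}\|g-c\|_{H^{-m}(\ca B)}\lesssim\|\nabla g\|_{H^{-m-1}(\ca B)},\qquad m=0,1.
\]
It shows that $T$ is within $C\de$ of a constant in $L^2(\ca B)$. Since $p_{yy}=\p_y(u_t+p_y)-\p_tu_y$, all second derivatives of $p$ are $O(\de)$ in $H^{-2}(\ca B)$. So $p$ is within $C\de$ of an affine function, whose gradient must be $\nabla p^\sharp(t,y)+O(\de)$. As $\sfs$ is a smooth function of $(p,T)$, we obtain $\omega\lesssim\de+|p_y^\sharp|$.

Let $\phi$ be a cutoff equal to $1$ on $R$ and supported in $2R$, with $\|\nabla\phi\|_{L^2}\le C$. We have
\[
(p_y^\sharp)^2=p_y^\sharp(u_t+p_y)^\sharp-p_t^\sharp u_y^\sharp-\p_t(u^\sharp p_y^\sharp)+\p_y(u^\sharp p_t^\sharp).
\]
We multiply by $\phi^2$ and integrate. Since $u$ is bounded, Young's inequality gives $\int\phi^2(p_y^\sharp)^2\lesssim1+\int\phi^2\de^2$, which proves \eqref{Cacc_eq}.
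\end{proof}

\section{Relative entropy argument}\label{sec_relative}

In this section we return to macroscopic variables, and prove Theorem \ref{main} assuming Proposition \ref{key}. Multiplying $F^\ep$ and $\ep$ by a common factor which tends to $1$, we may assume that $F^\ep$ and $\bar V$ have the same total mass. The $H$-theorem and \eqref{H1} give
\begin{equation}\label{total}
\iint\sfd(F^\ep)\dd y\dd t\le C\ep.
\end{equation}
We set $\ca H(t)=\limsup_{\ep\to0}\int H(F^\ep(t)|M_{\bar V(t)})\dd x$.

\begin{lemma}\label{continuity}
For $t\le t'$ we have $\ca H(t')\le\ca H(t)+o(1)$, uniformly as $t'-t\to0$.
\end{lemma}

\begin{proof}
The moment $\iint\br\xi^4F^\ep$ is uniformly bounded. For $t\ge\ep$ this follows from Theorem \ref{IS}. For $t\le\ep$ we use the Povzner inequality
\[
\int_{\mathbb S^2}b\,\big(|\xi'|^4+|\xi_*'|^4-|\xi|^4-|\xi_*|^4\big)\dd\sigma\le C|\xi|^2|\xi_*|^2,
\]
which with \eqref{H1} bounds the logarithmic derivative of the moment by $C/\ep$. Hence, for smooth $V(x)$,
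\[
\frac{\dd}{\dd t}\int H(F^\ep|M_V)\dd x\le-\iint\xi_1F^\ep\,\p_x\log M_V\dd\xi\dd x\le C_V.
\]
By \eqref{H1}, the integral on the left is Lipschitz in $V$ for the $L^1$ norm, as long as $V$ takes values in a compact set of states. We take for $V$ a mollification of $\bar V(t)$, and use that $\bar V\in C([0,t_*];L^1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{continuity}, it suffices to show that $\ca H(t_0)=0$ implies $\ca H=0$ on some interval $[t_0,t_0+r]$, when $t_0<t_*$. We take $t_0+r<t_*$, translate $t_0$ to $0$, and normalize the mass coordinates $y^\ep$ and $\bar y$ of the two solutions to vanish at $(0,0)$.

\emph{Step 1: the Euler solution.} We cover the circle by finitely many of the neighbourhoods in Definition \ref{regular}, with centres $y_i$. For small $r$ and $0<t\le r$, the solution $\bar U(t,y)$ is discontinuous only on the lines $y=y_i$, across which $\bar u$ and $\bar p$ are continuous, and on finitely many shocks. Between these curves it is Lipschitz for $t$ bounded away from $0$, and $\bar u_y\ge-C$. The shocks lie in disjoint intervals of the form $(y_i-\ell,y_i)$ or $(y_i,y_i+\ell)$, in which $\bar U$ is uniformly Lipschitz on each side of the shock.

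We describe the construction for a left shock $y=\bar h(t)$ in $(-\ell,0)$, with states $U_\pm(t)$. It is to be made simultaneously for all shocks. Let $\sfj$ and $a$ be given by Proposition \ref{key} for the shock at $t=0$. We reduce $r$ so that the proposition applies for all $t\le r$, and so that the curves below stay in $(-\ell/2,0)$.

\emph{Step 2: the shift.} Fix $\de\in(0,r)$, and solve
\[
(h^\ep)'=-\sfj\big(F^\ep(t,h^\ep)\big),\qquad h^\ep(\de)=\bar h(\de).
\]
For $t\in[\de,r]$, let $F^\ep_t=F^\ep(t+\ep\,\cdot\,,h^\ep(t)+\ep\,\cdot\,)$. Freezing $F^\ep$ in time before $\de/2$ and after the final time, we regard $F^\ep_t$ as an element of $\Omega_0$. By Theorem \ref{IS} and \eqref{H2}, all limit points as $\ep\to0$ lie in $\Omega$.

Any sequence $\ep\to0$ has a subsequence along which $h^\ep\to h$ uniformly, and the image of Lebesgue measure under $t\mapsto(t,F^\ep_t)$ converges weakly to a measure $\PP_t(\mathrm dF)\dd t$. Since $\Phi_{t'}F^\ep_t=F^\ep_{t+\ep t'}$, the probability measure $\PP_t$ is invariant for almost every $t$. Also $h'(t)=-\int\sfj_0\dd\PP_t$. Let $\Delta=h-\bar h$, and let $\Gamma_z^t$ be $\Gamma_z$ for the states $U_\pm(t)$. Proposition \ref{key} and dominated convergence give
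\begin{equation}\label{gain}
\lim_{z\to\infty}\lim_{\ep\to0}\int_\de^t\Gamma_z^{t'}(F^\ep_{t'})\dd t'\le-c\int_\de^t|\Delta'|^2\dd t'.
\end{equation}

\emph{Step 3: the shifted solution.} Let $\phi(t,\cdot)$ be the piecewise affine hat function which equals $1$ at $h(t)$ and vanishes outside $(-\ell,0)$. We define
\[
\tilde U(t,y)=\bar U\big(t,y-\Delta(t)\phi(t,y)\big),\qquad W=1+(a^{-1}-1)\,\phi\,1_{y<h(t)}.
\]
The shock of $\tilde U$ is at $h(t)$, with states $U_\pm(t)$. Since $h$ and $\bar h$ are both comparable to $-t$, the derivatives of $\Delta\phi$ are $O(\varrho)$, where $\varrho=|\Delta'|+|\Delta|/t$. Away from its discontinuities, $\tilde U$ therefore satisfies $\tilde u_y\ge-C$ and
\[
\tilde u_t+\tilde p_y=O(\varrho),\qquad\tilde p_t+\sfc(\tilde U)^2\tilde u_y=O(\varrho),\qquad\tilde T_t+\tfrac23\tilde p\,\tilde u_y=O(\varrho).
\]
Here and below, constants are independent of $\de$ unless indicated. For $\ca E=\ca E(F^\ep|\tilde U)$ and $\ca Q=\ca Q(F^\ep|\tilde U)$, the balance laws and the relation $T\dd\sfs=\frac32\dd T+p\dd\tau$ give
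\begin{align*}
\ca E_t+\ca Q_y&\le-(u-\tilde u)(\tilde u_t+\tilde p_y)+(\tau-\tilde\tau)\tilde p_t-(S-\tilde\sfs)\tilde T_t-(p+\varpi-\tilde p)\tilde u_y-J\tilde T_y\\
&\le-\tilde u_y\Big[p-\tilde p+\sfc(\tilde U)^2(\tau-\tilde\tau)-\tfrac23\tilde p\,(\sfs-\tilde\sfs)\Big]+C\varrho\,|U-\tilde U|+C_\de\sfd^{1/2}.
\end{align*}
The bracket is the Taylor remainder of the convex function $p=\tau^{-5/3}e^{2\sfs/3}$, so it lies between $0$ and $C\ca E$. The weight $W$ has bounded derivatives on each side of $h$, and $|\ca Q|\lesssim\ca E+\sfd^{1/2}$. Hence
\begin{equation}\label{bulk}
(W\ca E)_t+(W\ca Q)_y\le C\ca E+C\varrho\,\ca E^{1/2}+C_\de\sfd^{1/2}.
\end{equation}

\emph{Step 4: the estimate.} We integrate \eqref{bulk} outside the zones $|y-h^\ep(t)|<\ep z$. On each side of a zone we use the values of $\tilde U$ and $W$ from the same side of $h$, extended by constants in $y$ if necessary. This affects only a set of vanishing measure. The boundary term from a zone is $a^{-1}\Gamma_z^t(F^\ep_t)+o(1)$. The last term of \eqref{bulk} is negligible by \eqref{total}.

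On a line $y=y_i$, the jump of $\ca Q$ is $O(|J|)$. By \eqref{total}, we may translate $F^\ep$ in $y$ by at most $\ep^{1/2}$, before Step 2, so that $\sum_i\int\sfd(t,y_i)\dd t\le C\ep^{1/2}$. These terms are then negligible too.

Let $e(t)=\limsup\int W\ca E\dd y$ along the subsequence. Letting $\ep\to0$ and then $z\to\infty$, we obtain from \eqref{gain}
\[
e(t)+c\sum\int_\de^t|\Delta'|^2\le e(\de)+C\int_\de^t\Big(e+\sum\varrho\,e^{1/2}\Big),
\]
with sums over the shocks. Since $\Delta(\de)=0$, Hardy's inequality gives $\int_\de^t\varrho^2\le C\int_\de^t|\Delta'|^2$. The inequalities of Young and Gr\"onwall then yield $e(t)+\sum\Delta(t)^2\le Ce(\de)$. As $\|\tilde U(t)-\bar U(t)\|_{L^1}\le C\sum|\Delta(t)|$ and the sequence was arbitrary, the function $\bar e(t)=\limsup_{\ep\to0}\int\ca E(F^\ep(t)|\bar U(t))\dd y$ satisfies
\begin{equation}\label{ebar}
\bar e(t)\le C\big(\bar e(\de)+\bar e(\de)^{1/2}\big),\qquad\de\le t\le r.
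\end{equation}

\emph{Step 5: conclusion.} By \eqref{EH}, each of $\bar e(t)$ and $\ca H(t)$ is bounded by a multiple of the other, plus a multiple of
\[
\limsup_{\ep\to0}\big\|\bar U(t,y^\ep(t,\cdot))-\bar U(t,\bar y(t,\cdot))\big\|_{L^1}.
\]
The maps $y^\ep(t,\cdot)$ are uniformly bi-Lipschitz and $\{\bar U(t)\}$ is compact in $L^1$. So this error is small with $\|y^\ep(t)-\bar y(t)\|_\infty$, uniformly in $t$. At time $\de$ the latter is at most $C\de+o(1)$, and Lemma \ref{continuity} gives $\bar e(\de)\to0$ as $\de\to0$. By \eqref{ebar}, $\bar e=0$ on $(0,r]$.

The inverse maps $x^\ep(t,y)$ have gradient $(u^\ep,\tau^\ep)$, which now converges in $L^1$. Hence $y^\ep\to\bar y$ uniformly, and $\ca H=0$ on $[0,r]$. Convergence in $L^1$ follows from the Csisz\'ar--Kullback inequality, and \eqref{anomaly} follows from the $H$-theorem and \eqref{EH}.
\end{proof}

\section{Decay of entropy waves}\label{sec_entropy}

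We fix a function $\sfj$ and an ergodic invariant measure $\PP$ on $\Omega$. We define the mean fluxes through the curve $y=h(t)+z$ by
\[
j=\EE\sfj_0,\qquad\bm=\EE\big[(\bF+\sfj_0\bU)(F(0,z))\big],\qquad j\,\sfs_z=\EE\big[(J+\sfj_0S)(F(0,z))\big].
\]
We integrate \eqref{laws} over $\{0<t<1,\ z<y-h(t)<z'\}$, which is legitimate because the fields are continuous. By invariance, the terms at $t=0$ and $t=1$ cancel in the mean. It follows that $\bm$ is independent of $z$, and that
\begin{equation}\label{mean_production}
\EE\,\mm\big(\{0<t<1,\ z<y-h(t)<z'\}\big)=j(\sfs_{z'}-\sfs_z).
\end{equation}
Thus $\sfs_z$ is nondecreasing. It is also bounded, so it has limits $\sfs^\pm$ as $z\to\pm\infty$.

\begin{proposition}\label{RH}
There are states $U^\pm$, lying in a compact set which depends only on $\ca K$ and $j_*$, such that
\[
\bF(U^\pm)+j\,\bU(U^\pm)=\bm,\qquad\sfs(U^\pm)=\sfs^\pm.
\]
\end{proposition}

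In other words, the layer either produces no entropy, or produces it at exactly the rate of an Euler shock with the same mean speed and fluxes. The proof occupies this section and the next. We treat only $U^+$. The reflection $(t,y)\mapsto(-t,-y)$ exchanges the two sides of the marker and changes only the sign of $\mm$, and the argument below uses only the bounds on $|\mm|$.

By Birkhoff's ergodic theorem, for almost every $F$ we have, as $t\to\pm\infty$,
\begin{equation}\label{Birkhoff}
h(t)=-jt+o(t),\qquad\int_0^t(\bF+\sfj\,\bU)(t',h(t'))\dd t'=t\,\bm+o(t).
\end{equation}
On large scales, the region behind the marker is therefore the half-plane $\HH=\{y+jt>0\}$.

\begin{lemma}\label{freezing}
For almost every $F$, every compact rectangle $R\subset\HH$ and every $c>0$, we have
\[
\frac1L\int\big(|\sfs-\sfs^+|+|\varpi|+|q|\big)(t,g(t))\dd t\to0\qquad\text{as }L\to\infty,
\]
uniformly over $C^1$ arcs $y=g(t)$ contained in $LR=\{(Lt,Ly):(t,y)\in R\}$ with $c\le|g'|\le1/c$.
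\end{lemma}

\begin{proof}
Each estimate below is proved for all $R$, so we may enlarge $R$ slightly from one step to the next.

\emph{Step 1: the dissipation is small.} Let $\eta_z=j(\sfs^+-\sfs_z)$. By \eqref{mean_production} and Birkhoff's theorem, almost surely
\begin{equation}\label{tail}
\mm\big(\{|t|<L,\ y>h(t)+z\}\big)\le2L\eta_z+o(L)\qquad\text{for all }z\in\mathbb N.
\end{equation}
Since $\eta_z\to0$, we get $\mm(LR)=o(L)$. Covering $R$ by small squares and using \eqref{Cacc_eq}, we find $\int_{LR}\omega^2=o(L)$. By \eqref{pointwise} and H\"older's inequality, it follows that
\begin{equation}\label{sup_small}
\int\sup_{y\,:\,(t,y)\in LR}\big(|J^\sharp|+|\sfs-S^\sharp|+|\varpi|+|q|\big)\dd t=o(L).
\end{equation}

\emph{Step 2: convergence in area.} Let $k_\lambda(y)=\lambda^{-1}k(y/\lambda)$ be a smooth compactly supported probability density at the diffusive scale $\lambda=L^{1/2}$. Let $S^\lambda(t,y)=\int k_\lambda(y'-y)S(t,y')\dd y'$, and set
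\[
f(t)=\big[J-h'(t)(S-\sfs^+)\big](t,h(t)+z),\qquad f_n(t)=\frac1n\int_t^{t+n}f.
\]
The process $f$ is stationary with mean $-\eta_z$. For $(t,y)\in LR$, we test $S_t+J_y=\mm$ against $k_\lambda(y'-y)$ on $\{t'<t,\ y'>h(t')+z\}$, and obtain
\[
S^\lambda(t,y)-\sfs^+=\int k_\lambda(h(t')+z-y)f(t')\dd t'+\iint k_\lambda'(y'-y)J+\iint k_\lambda(y'-y)\dd\mm.
\]
All integrands are supported in $|t'|,|y'|\le CL$. The weight in the first integral has Lipschitz constant $O(\lambda^{-2})$ and support of length $O(\lambda)$. So we may replace $f$ by $f_n$, with error $O(n/\lambda)$. By \eqref{tail} and $J^2\lesssim\sfd$, the integral of $|J|$ over the region is at most $CL^{3/2}(\eta_z+o(1))^{1/2}$. We integrate in $y$, use $\|k_\lambda'\|_{L^1}\le CL^{-1/2}$, and apply Birkhoff's theorem to $|f_n|$. This gives
\[
\limsup_{L\to\infty}\frac1{L^2}\int_{LR}|S^\lambda-\sfs^+|\le C\big(\EE|f_n(0)|+\eta_z^{1/2}+\eta_z\big).
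\]
By ergodicity $\EE|f_n(0)|\to\eta_z$ as $n\to\infty$. Letting $z\to\infty$, we see that the left side vanishes. On the other hand, Poincar\'e's inequality and \eqref{pointwise} give
\[
\int_{LR}|S^\sharp-(S^\lambda)^\sharp|^2\le C\lambda^2o(L)=o(L^2).
\]
Hence $\int_{LR}|S^\sharp-\sfs^+|=o(L^2)$.

\emph{Step 3: convergence on arcs.} Let $A_0=(S^\sharp-\sfs^+)^2$ and $A_1=2(S^\sharp-\sfs^+)J^\sharp$. Then
\[
\p_tA_0+\p_yA_1=2J^\sharp S^\sharp_y+2(S^\sharp-\sfs^+)\mm^\sharp,
\]
which has norm $o(L)$ in $L^1(LR)$ by Step 1. By Green's formula, the flux $\int(g'A_0-A_1)\dd t$ changes by at most $C\nu L+o(L)$ when the arc is translated in $y$ by at most $\nu L$, for small $\nu>0$. The average of the flux over these translations is $o(L)$ by Step 2. Since $\nu$ is arbitrary, the flux through the arc itself is $o(L)$. As $g'$ has constant sign and $|g'|\ge c$, the lemma now follows from \eqref{sup_small}.
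\end{proof}

\section{Decay of sound waves}\label{sec_sound}

We fix one $F$ satisfying \eqref{Birkhoff} and Lemma \ref{freezing}, and let $\tau_{\min}=\inf\tau$. In this section $T$ and $p$ denote the isentropic functions
\[
T=e^{2\sfs^+/3}\tau^{-2/3},\qquad p=T/\tau.
\]
We note that $T$ is a strictly concave function of $p$, with derivative $\frac25\tau$. We set $p_{\max}=p(\tau_{\min})$.

\subsection{Monotone potentials}

The conservation laws provide potentials $\bP=(x,\psi,\chi)$ with $\bP_y=\bU$, $\bP_t=-\bF$ and $\bP(0,0)=0$. For a parameter $p_0\in(0,p_{\max}]$, we let $\tau_0,T_0$ be the corresponding isentropic values. Writing $\bm=(m_1,m_2,m_3)$, we define
\begin{gather*}
u_0=(m_2-p_0)/j,\qquad\kappa=(27T_0/20)^{1/2},\\
X=\chi-u_0\psi+\tfrac12u_0^2y-\tfrac12p_0(x-u_0t)-T_0y,\qquad Y=\psi-u_0y+p_0t.
\end{gather*}
Where $(\bU,\bF)$ are those of an isentropic state $(\tau,u)$, we have
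\begin{equation}\label{XY}
\begin{aligned}
X_y&=\tfrac12(u-u_0)^2+\tfrac32T-\tfrac12p_0\tau-T_0,&\qquad Y_y&=u-u_0,\\
X_t&=-(p+\tfrac12p_0)(u-u_0),&Y_t&=p_0-p.
\end{aligned}
\end{equation}

\begin{lemma}\label{algebra}
Let $A=\frac32p_0\kappa$ and $\alpha(\tau)=(p+\frac12p_0)^2/A$. If \eqref{XY} holds with $\tau\le8\tau_0$, then
\[
(\p_t+\alpha\p_y)(X+\kappa Y)\ge0\qquad\text{and}\qquad(\p_t-\alpha\p_y)(X-\kappa Y)\le0.
\]
\end{lemma}

\begin{proof}
With $P=p+\frac12p_0$, completing the square gives
\[
\pm2A\,(\p_t\pm\alpha\p_y)(X\pm\kappa Y)=\big(P(\kappa\pm(u-u_0))-A\big)^2+P^2f(\tau),
\]
where $f=A^2P^{-2}-\kappa^2-2T_0-p_0\tau+3T$. It remains to show $f\ge0$. By scaling we may take $\tau_0=p_0=1$, so that
\[
f(\tau)=\tfrac{243}{80}\big(\tau^{-5/3}+\tfrac12\big)^{-2}-\tfrac{67}{20}-\tau+3\tau^{-2/3}.
\]
Then $f'=\frac{81}8\tau^{-8/3}P^{-3}-2P$ has the sign of $\frac32-(\tau^{-1}+\frac12\tau^{2/3})$. The function in parentheses equals $\frac32$ at $\tau=1$, decreases up to $\tau=3^{3/5}$, and then increases. So $f$ decreases on $(0,1)$, and on $(1,\infty)$ it first increases and then decreases. Since
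\[
f(1)=0,\qquad f(8)=\tfrac{243}{80}\cdot\tfrac{1024}{289}-\tfrac{53}5>0,
\]
we have $f\ge0$ on $(0,8]$.
\end{proof}

Because $F$ is smooth, the equations $y'=\pm\alpha(\tau(t,y))$ have solutions, and the monotonicity along them survives in weak limits. The use of such curves is inspired by Dafermos's treatment of continuous solutions of scalar laws \cite{Daf}.

\begin{definition}\label{wake}
A \emph{wake} is a Lipschitz map $\bP=(x,\psi,\chi)$ on $\overline\HH$ with the following properties.
\begin{itemize}
\item[(W1)] $\bP(t,-jt)=-t\,\bm$.
\item[(W2)] At almost every point there is a probability measure on the isentropic states with $\tau_{\min}\le\tau\le8\tau_{\min}$ and $|u|\le\max_{\ca K}|u|$, whose averages satisfy
\[
\bP_y=\br\bU,\qquad\bP_t=-\br\bF,\qquad x_t\psi_y-x_y\psi_t=\br{u^2+T}.
\]
\item[(W3)] For each $p_0\in(0,p_{\max}]$, through each point of $\HH$ there pass Lipschitz curves $y=g^\pm(t)$, $t\in\RR$, with $\alpha(8\tau_{\min})\le\pm(g^\pm)'\le\alpha(\tau_{\min})$. On time intervals where these curves stay in $\HH$, $X+\kappa Y$ is nondecreasing along $g^+$ and $X-\kappa Y$ is nonincreasing along $g^-$.
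\end{itemize}
\end{definition}

Property (W3) carries the essential information. Indeed, the isentropic system has nonconstant weak solutions which conserve energy and have affine boundary potentials \cite{Conv}.

\begin{lemma}\label{recurrent}
There exists a wake which is the locally uniform limit of its own translates $\bP(t+t_n,y-jt_n)+t_n\bm$ along a sequence $t_n\to-\infty$.
\end{lemma}

\begin{proof}
We take a locally uniform limit of the rescaled potentials $L^{-1}\bP(Lt,Ly)$ of $F$ as $L\to\infty$. It satisfies (W1) by \eqref{Birkhoff}.

Property (W2) says that the gradient and the Jacobian together lie in a fixed compact convex set. For $F$ the Jacobian is $u^2+\tau\bF_2$. So by \eqref{ratio}, (W2) holds up to an error $O(|\sfs-\sfs^+|+|\varpi|+|q|)$. After rescaling, this error tends to zero in $L^1_{\rm loc}(\HH)$, by Lemma \ref{freezing} applied to straight lines. Gradients and Jacobians are weakly continuous \cite{Tar}, so the limit satisfies (W2).

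For (W3) we take limits of rescaled solutions of $y'=\pm\alpha(\tau(t,y))$. Lemma \ref{algebra} applies because $\tau\le8\tau_{\min}\le8\tau_0$. It gives monotonicity up to the integral of the same error along the curve, which vanishes in the limit by Lemma \ref{freezing}.

The set of wakes is thus nonempty. It is invariant under the translations in the statement, and it is compact by the same limiting arguments. Any element of a minimal closed invariant subset has the required recurrence.
\end{proof}

\subsection{Sign conditions}

We fix a wake as in Lemma \ref{recurrent}. On $\p\HH$ we have $Y=0$ and $X=\beta t$, where the constant $\beta$ depends continuously on $p_0$. The functions
\[
Z^\pm=X-\beta t\pm\kappa Y
\]
vanish on $\p\HH$, so $|Z^\pm|\le C(y+jt)$. Let $\Pi\in(0,p_{\max}]$ be the supremum of the averages of $-\psi_t=\br p$ over segments $y=\mathrm{const}$ starting on $\p\HH$. Since $Y_t=p_0+\psi_t$, we have $Y\ge0$ on $\HH$ if and only if $p_0\ge\Pi$.

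\begin{lemma}\label{signs}
If $\beta\le0$, then $Z^+\ge0$. If $\beta>0$ and $p_0<\Pi$, then $Z^-\ge0$.
\end{lemma}

\begin{proof}
Followed backward in time, every curve $g^+$ reaches $\p\HH$. If $\beta\le0$ then $Z^+$ is nondecreasing along it, and the first claim follows.

Now let $\beta>0$, so that $Z^-$ decreases at rate at least $\beta$ along the curves $g^-$. We first show that $Z^-$ does not take both signs. Suppose that it is positive at a point with time $t_1$, and negative elsewhere. By recurrence it is negative at points with times $t_n'\to-\infty$, at a fixed distance from $\p\HH$. The forward curve $g^-$ from such a point has $Z^-<-\beta(t-t_n')$, so it moves away from $\p\HH$ at a linear rate. Likewise, the backward curve $g^-$ from the first point has $Z^->\beta(t_1-t)$, and moves away from $\p\HH$ at a linear rate in the past. For large $n$, these two curves are in opposite order at the times $t_n'$ and $t_1$. They must meet, which is impossible because $Z^-$ has opposite signs on them.

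It remains to exclude the case $Z^-\le0$ on $\HH$. In that case the backward curve $g^-$ from any $(t,y)\in\HH$ reaches $\p\HH$, at a time $t_-$, since otherwise $Z^-$ would become positive. The backward curve $g^+$ reaches $\p\HH$ at a time $t_+$. From $-jt_+<y<-jt_-$ we get $t_-<t_+$. Hence at $(t,y)$,
\[
2\kappa Y=(X+\kappa Y)-(X-\kappa Y)\ge\beta t_+-\beta t_->0.
\]
This contradicts $p_0<\Pi$.
\end{proof}

Let $w=m_1+u_0+\frac45j\tau_0$, and define $\Lambda=2(X-\beta t)+wY$. We may write this in three ways:
\begin{equation}\label{three}
\Lambda=2Z^++(w-2\kappa)Y=2Z^-+(w+2\kappa)Y=\Big(1+\frac w{2\kappa}\Big)Z^++\Big(1-\frac w{2\kappa}\Big)Z^-.
\end{equation}

\begin{lemma}\label{base}
There exists $p_0\in(0,\Pi]$ for which $\Lambda\ge0$ on $\HH$.
\end{lemma}

\begin{proof}
All quantities are continuous in $p_0$, and $w>2\kappa$ for small $p_0$. Let $p_b$ be the largest number in $(0,\Pi]$ such that $w\ge-2\kappa$ on $(0,p_b]$. Let $p_a$ be the largest number in $(0,p_b]$ at which $w\ge2\kappa$. At $p_a$, either $w=2\kappa$ or $p_a=\Pi$, so $(w-2\kappa)Y\ge0$. Similarly $(w+2\kappa)Y\ge0$ at $p_b$.

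If $\beta(p_a)\le0$, we take $p_0=p_a$ and use the first form in \eqref{three}. If $\beta(p_b)>0$, we take $p_0=p_b$ and use the second. Otherwise, we let $p_0$ be the first zero of $\beta$ in $(p_a,p_b]$. There $|w|\le2\kappa$, and we use the third form. In each case the required signs of $Z^\pm$ follow from Lemma \ref{signs}, that of $Z^-$ by approaching $p_0$ from below.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Proposition \ref{RH}]
We take $p_0$ from Lemma \ref{base}, and set
\[
\zeta=x-u_0t+\tfrac45\tau_0y+wt,\qquad I=\big\langle T_0+\tfrac25\tau_0(p-p_0)-T\big\rangle.
\]
By strict concavity, $I\ge0$, with equality only if the measure in (W2) is concentrated on $\tau=\tau_0$. The last identity of (W2) can be written as
\begin{equation}\label{variance}
\br{u^2}-\br u^2=\br p\br\tau-\br T.
\end{equation}
Using this and the averages of \eqref{XY}, we compute
\begin{align*}
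Y_t\zeta_y-Y_y\zeta_t+\Lambda_y
&=(p_0-\br p)\big(\br\tau+\tfrac45\tau_0\big)+\br{u^2}-\br u^2+3\br T-p_0\br\tau-2T_0\\
&=-2I.
\end{align*}
By (W1), $\zeta$ vanishes on $\p\HH$, and $\zeta_y\ge\frac45\tau_0$. So $(t,\zeta)$ are bi-Lipschitz coordinates mapping $\HH$ onto $\{\zeta>0\}$. In these coordinates the identity reads
\[
\p_tY+\p_\zeta\Lambda=-2I/\zeta_y.
\]
We integrate it over $|t|<t_1$, $0<\zeta<\zeta_1$. Since $\Lambda=0$ at $\zeta=0$, $\Lambda\ge0$ at $\zeta=\zeta_1$, and $|Y|\le C\zeta$, we obtain $\iint I\dd y\dd t\le C\zeta_1^2$ independently of $t_1$.

Thus $I$ is integrable on every strip along $\p\HH$, and its translates tend to zero locally. But $I$ is an affine function of $\nabla\bP$ and the Jacobian, so it is weakly continuous. By recurrence, $I=0$.

It follows that $x_y=\tau_0$ and $\psi_t=-p_0$, and by \eqref{variance} the measure in (W2) is a Dirac mass. Its velocity $u=x_t=\psi_y$ is independent of both $y$ and $t$. The wake is therefore the potential of a constant state $U^+$ with entropy $\sfs^+$, and (W1) gives $\bF(U^+)+j\,\bU(U^+)=\bm$. The bounds on $U^+$ follow from (W2) and $|\sfs^+|\le C(1+1/j_*)$.
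\end{proof}

\section{Macroscopic stability estimates}\label{sec_macro}

It remains to prove Proposition \ref{key}. We write $G_j(U|\bar U)=(\ca Q+j\ca E)(M_U|\bar U)$. For fixed $j$ and $\bar U$, this is an affine function of $\bF(U)+j\,\bU(U)$, minus $j\bar T\sfs(U)$. The mean of $(\ca Q+\sfj_0\ca E)(F(0,z)|\bar U)$ is the same function of $\bm$ and $\sfs_z$. For an ergodic measure, $\EE\Gamma_z$ is therefore nonincreasing, and Proposition \ref{RH} gives
\begin{equation}\label{limit}
\lim_{z\to\infty}\EE\Gamma_z=a\,G_j(U^+|U_+)-G_j(U^-|U_-).
\end{equation}

We recall the Hugoniot curve. For $\mu=j/\sfc(U)>1$, there is exactly one state $U[j]\ne U$ with the same value of $\bF+j\,\bU$. It is given by
\[
\frac{\tau[j]}\tau=\frac{\mu^2+3}{4\mu^2},\qquad\frac{p[j]}p=\frac{5\mu^2-1}4,\qquad u[j]=u+j(\tau[j]-\tau).
\]
The entropy jump $[\sfs]=\sfs(U[j])-\sfs(U)$ satisfies
\[
\mu\frac{\dd[\sfs]}{\dd\mu}=15\cdot\frac{\mu^2-1}{5\mu^2-1}\cdot\frac{\mu^2-1}{\mu^2+3}.
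\]
Both fractions are positive and have positive derivatives. So $[\sfs]>0$, and $j[\sfs]$ has positive second derivative in $j$. For a left shock, the function
\begin{equation}\label{concave}
j\mapsto G_j(U_-[j]\,|\,U_+)=G_j(U_-|U_+)-T_+\,j[\sfs]
\end{equation}
therefore has negative second derivative for $j>\sfc(U_-)$. It vanishes to second order at $\bar\jmath$, since $G_j(U|\bar U)=O(|U-\bar U|^2)$. In particular $G_{\sfc(U_-)}(U_-|U_+)<0$.

\begin{proof}[Proof of Proposition \ref{key}]
By the ergodic decomposition and Jensen's inequality, it suffices to treat ergodic measures. Let $(U_-^0,U_+^0,\bar\jmath^{\,0})$ be the given shock.

\emph{Step 1: the marker.} To second order in $U-\bar U$, we have $|\ca Q(M_U|\bar U)|\le\sfc(\bar U)\,\ca E(M_U|\bar U)$ by the Cauchy--Schwarz inequality. We can thus choose $j_*\in(\sfc(U_-^0),\bar\jmath^{\,0})$, a closed ball $\ca O$ about $U_-^0$ on which $\sfc<j_*$, and $c_1>0$, such that
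\begin{equation}\label{O}
G_{j_*}(U|U_+^0)\le-2c_1,\qquad G_j(U|U')\ge c_1|U-U'|^2\qquad\text{for }U,U'\in\ca O,\ j\ge j_*.
\end{equation}
Write $\ca E^0,\ca Q^0$ for the quantities relative to $U_-^0$, and $r(F)=\|F-M_{U_-^0}\|_{L^2}$. Given $\de>0$, compactness provides $N>2\bar\jmath^{\,0}$ such that $|\ca Q^0|\le\frac12N\ca E^0$ on $\ca K\cap\{r\ge2\de\}$. We let $\sfj$ equal $j_*$ for $r\le\de$ and $N$ for $r\ge2\de$, and interpolate linearly in $r$. Then, uniformly on $\ca K$ as $\de\to0$,
\begin{equation}\label{upstream}
\ca Q^0+\sfj\,\ca E^0\ge\tfrac12\,\sfj\,\ca E^0-o(1).
\end{equation}

\emph{Step 2: the upstream state.} We claim that the following holds for small $\de$. If
\begin{equation}\label{small}
\EE\big[(\ca Q^0+\sfj\,\ca E^0)(F(0,0))\big]\le\de,
\end{equation}
then every state $U$ in a fixed compact set with $\bF(U)+j\,\bU(U)=\bm$ and $\sfs(U)\le\sfs_0$ belongs to $\ca O$.

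Indeed, \eqref{upstream} and \eqref{small} give $\EE[\sfj\,\ca E^0]\to0$ as $\de\to0$. For every $\eta>0$, each of $\bU,\bF,S,J$ differs from its value at $M_{U_-^0}$ by at most $\eta+C_\eta\ca E^0$, by compactness. Since $\sfj\ge j_*$, it follows that
\[
j^{-1}\bm-j^{-1}\bF(U_-^0)-\bU(U_-^0)\to0,\qquad\sfs_0\to\sfs(U_-^0).
\]
Along a subsequence $j\to j_\infty\in[j_*,\infty]$. A limit point of $U$ is then either $U_-^0$, or $U_-^0[j_\infty]$ with $j_\infty<\infty$. The latter is excluded because it has larger entropy. This proves the claim, and we fix $\de$ accordingly.

\emph{Step 3: the estimate.} Let $(U_-,U_+,\bar\jmath)$ be close to the given shock. Since $j\le N$, a negative constant upper bound for the limit is sufficient. There are three cases.

If \eqref{small} fails, then $\lim\EE\Gamma_z\le\EE\Gamma_0\le Ca-\de/2$.

If \eqref{small} holds and $U^+\ne U^-$, then $U^-\in\ca O$ by Step 2, and $U^+=U^-[j]$. The function $(j,U)\mapsto G_j(U[j]\,|\,U_+)$ is smooth on $[j_*,N]\times\ca O$, and its gradient vanishes at $(\bar\jmath,U_-)$. By the concavity of \eqref{concave} and Young's inequality,
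\[
G_j(U^+|U_+)\le-c(j-\bar\jmath)^2+C|U^--U_-|^2.
\]
By \eqref{O}, the limit \eqref{limit} is at most $-ac(j-\bar\jmath)^2$ once $Ca\le c_1$.

If \eqref{small} holds and $U^+=U^-$, then $\mm=0$ almost surely, by \eqref{mean_production}. By Lemma \ref{CE} and ergodicity, the measure is concentrated on a single constant Maxwellian $M_U$. We have $j=\sfj(M_U)$ and $U\in\ca O$, and
\[
\EE\Gamma_z=a\,G_j(U|U_+)-G_j(U|U_-).
\]
If $r(M_U)\le\de$, then $j=j_*$, and this is at most $-ac_1$ by \eqref{O}. Otherwise $|U-U_-|$ is bounded below, and it is at most $Ca-c$.

Taking $a$ sufficiently small proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABN} D. Albritton, J. Bedrossian, M. Novack, \emph{Kinetic shock profiles for the Landau equation}, Ars Inven. Anal. (2026); arXiv:2402.01581.

\bibitem{AG} C. Amrouche, V. Girault, \emph{Decomposition of vector spaces and application to the Stokes problem in arbitrary dimension}, Czechoslovak Math. J. 44 (1994), 109--140.

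\bibitem{Caf} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. 33 (1980), 651--666.

\bibitem{CN} R. E. Caflisch, B. Nicolaenko, \emph{Shock profile solutions of the Boltzmann equation}, Comm. Math. Phys. 86 (1982), 161--194.

\bibitem{CFL} G.-Q. Chen, H. Frid, Y. Li, \emph{Uniqueness and stability of Riemann solutions with large oscillation in gas dynamics}, Comm. Math. Phys. 228 (2002), 201--217.

\bibitem{CKK} M. Choe, M.-J. Kang, C. Kim, \emph{Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks}, arXiv:2605.24392.

\bibitem{Conv} \emph{Convex integration solutions to the $p$-system with one entropy}, preprint, arXiv:2612.47080.

\bibitem{Daf} C. M. Dafermos, \emph{Continuous solutions for balance laws}, Ric. Mat. 55 (2006), 79--91.

\bibitem{DV} L. Desvillettes, C. Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. 159 (2005), 245--316.

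\bibitem{FKS} P. A. Ferrari, C. Kipnis, E. Saada, \emph{Microscopic structure of travelling waves in the asymmetric simple exclusion process}, Ann. Probab. 19 (1991), 226--244.

\bibitem{GMM} M. P. Gualdani, S. Mischler, C. Mouhot, \emph{Factorization of non-symmetric operators and exponential $H$-theorem}, M\'em. Soc. Math. Fr. 153 (2017).

\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang, T. Yang, \emph{The limit of the Boltzmann equation to the Euler equations for Riemann problems}, SIAM J. Math. Anal. 45 (2013), 1741--1811.

\bibitem{IMS} C. Imbert, C. Mouhot, L. Silvestre, \emph{Gaussian lower bounds for the Boltzmann equation without cutoff}, SIAM J. Math. Anal. 52 (2020), 2930--2944.

\bibitem{IS} C. Imbert, L. Silvestre, \emph{Global regularity estimates for the Boltzmann equation without cut-off}, J. Amer. Math. Soc. 35 (2022), 625--703.

\bibitem{KV16} M.-J. Kang, A. Vasseur, \emph{Criteria on contractions for entropic discontinuities of systems of conservation laws}, Arch. Ration. Mech. Anal. 222 (2016), 343--391.

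\bibitem{KV21} M.-J. Kang, A. Vasseur, \emph{Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems}, Invent. Math. 224 (2021), 55--146.

\bibitem{Kr} S. G. Krupa, \emph{Criteria for the $a$-contraction and stability for the piecewise-smooth solutions to hyperbolic balance laws}, Commun. Math. Sci. 18 (2020); arXiv:1904.09475.

\bibitem{LV} N. Leger, A. Vasseur, \emph{Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations}, Arch. Ration. Mech. Anal. 201 (2011), 271--302.

\bibitem{LY} T.-P. Liu, S.-H. Yu, \emph{Boltzmann equation: micro-macro decompositions and positivity of shock profiles}, Comm. Math. Phys. 246 (2004), 133--179.

\bibitem{MZ} G. M\'etivier, K. Zumbrun, \emph{Existence and sharp localization in velocity of small-amplitude Boltzmann shocks}, Kinet. Relat. Models 2 (2009), 667--705.

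\bibitem{Nis} T. Nishida, \emph{Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation}, Comm. Math. Phys. 61 (1978), 119--148.

\bibitem{Orb} \emph{Orbital stability and the vanishing viscosity limit for barotropic Navier--Stokes shocks of arbitrary strength}, preprint, arXiv:2612.44982.

\bibitem{SV} D. Serre, A. Vasseur, \emph{The relative entropy method for the stability of intermediate shock waves; the rich case}, Discrete Contin. Dyn. Syst. 36 (2016), 4569--4577.

\bibitem{Tar} L. Tartar, \emph{Compensated compactness and applications to partial differential equations}, in Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV, Pitman, 1979, 136--212.

\bibitem{TY} B. Temple, R. Young, \emph{The nonlinear theory of sound}, arXiv:2305.15623.

\bibitem{Wag} D. H. Wagner, \emph{Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions}, J. Differential Equations 68 (1987), 118--136.

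\bibitem{Wyn} D. Wynter, \emph{Shock profiles for the non-cutoff Boltzmann equation with hard potentials}, arXiv:2411.00971.

\bibitem{Yu} S.-H. Yu, \emph{Hydrodynamic limits with shock waves of the Boltzmann equation}, Comm. Pure Appl. Math. 58 (2005), 409--443.

\end{thebibliography}

\end{document}
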